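# Constant-degree sum-of-squares cannot beat √n for planted clique

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every fixed level of the sum-of-squares relaxation of maximum clique has value Θ(√n) on G(n,1/2) with high probability. Previous lower bounds lost a polylogarithmic factor at degree 4 and a factor exp(O(√log n)) at higher constant degrees. The proof does not use pseudo-calibration. It bounds a hypothetical certificate directly, by reflecting test graphs across minimum vertex cuts.

## 1. Introduction

For a graph $G$ on $[n]$, work with real polynomials modulo $x_i^2-x_i$ and $x_ix_j$ for nonedges $ij$. The monomials $x_I$, with $I$ a clique, form a basis. The degree-$2d$ sum-of-squares (SoS) relaxation of maximum clique is
$$\vartheta_d(G)=\max\ \tilde{\mathbb E}\sum_i x_i .$$
The maximum is over linear functionals on polynomials of degree at most $2d$ with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}f^2\ge0$ whenever $\deg f\le d$.

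Meka, Potechin and Wigderson [MPW] asked whether a constant number of SoS rounds can beat the square-root barrier. For $G\sim G(n,1/2)$, the following bounds were known to hold with high probability.

- $\vartheta_d\le\vartheta_1=\Theta(\sqrt n)$ [Juh], and in fact $\vartheta_1=(1+o(1))\sqrt n$ [PX].
- $\vartheta_d\ge2^{-O(d)}(\sqrt n/\log n)^{1/d}$ [MPW].
- $\vartheta_2\ge\sqrt n/\mathrm{polylog}\,n$ [HKP, RS].
- $\vartheta_d\ge n^{1/2-O(\sqrt{d/\log n})}$ [BHK+].

The last bound is the best known for general $d$. As Kunisky and Mao [KM] point out, it does not cover all clique sizes $o(\sqrt n)$. The order $\sqrt n$ was known at every fixed level of the weaker Lovász–Schrijver hierarchy [FK]. We prove it for SoS.

**Theorem 1.** For every $d\ge1$ there is $c_d>0$ such that, for all large $n$ and $G\sim G(n,1/2)$,
$$\Pr\big[\vartheta_d(G)\ge c_d\sqrt n\big]\ge1-\exp(-c_d\sqrt n).$$

Thus every fixed level has value $\Theta(\sqrt n)$ and integrality gap $\Theta(\sqrt n/\log n)$. Certifying any bound $o(\sqrt n)$ requires unbounded degree. Planting a $k$-clique raises $\vartheta_d$ by between $0$ and $k$, so for $k=o(\sqrt n)$ it changes the value only by a factor $1+o(1)$.

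Like [BHK+], we treat the optimization relaxation. We do not impose the axiom $\sum x_i=k$, for which see [Pang]. Our $c_d$ is far smaller than the $2^{-O(d)}$ one expects.

**Outline.** We suppose that a certificate exists and test it against signed counts of small graphs. Cauchy–Schwarz across a minimum cut replaces a test graph by the reflections of its two sides. Only boundedly many graphs matter in this process, however large the initial graph is. This gives a maximum principle (§4), which bounds a $t$-vertex test by $\Lambda^t$ with $\Lambda=\mathrm{polylog}\,n$ (§5).

The logarithms come from subgraphs that hang off a minimum cut and behave like Gaussians. Applying the maximum principle to their high moments improves $\Lambda$ to $\Lambda^{1-\gamma}$ (§6). Iteration makes $\Lambda$ constant (§7).

**Borrowed ideas.** Graph matrices, factorization at minimum cuts and intersection tradeoffs come from [AMP, BHK+]. The role of hanging subgraphs in logarithm-free norm bounds appears in [KPX]. We also use color-coding [AYZ], a well-linked decomposition as in [Chu], and Lovász's homomorphism-counting argument [Lov]. We prove the versions we need.

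## 2. Certificates and shapes

Fix $d$, let $n$ be large, and put $p=n^{-1/2}$. Let $A_{ij}=1$ on edges of $G$ and $A_{ij}=-1$ on nonedges. Constants depend only on $d$.

### The certificate

Fix $c\in(0,1]$. No estimate before §7 depends on $c$. Let $\mathcal E$ be the event $\vartheta_d(G)\le c\sqrt n$.

The uniform distribution on cliques is strictly feasible for the relaxation. So on $\mathcal E$, semidefinite duality gives vectors $f_I$, indexed by cliques of size at most $d$, with $|\sum_If_Ix_I|^2=c-p\sum_ix_i$. Put $f_I=0$ for all other $I$, and put $f=0$ outside $\mathcal E$. On $\mathcal E$, every clique $K$ satisfies
$$\sum_{I\cup J=K}f_I\cdot f_J=\begin{cases}c&|K|=0,\\-p&|K|=1,\\0&|K|\ge2.\end{cases}\tag{1}$$
Evaluation at cliques and Möbius inversion give $|f_I|\le2^d$.

### Shapes

A *shape* $\alpha$ is a simple graph with two vertex sets $U,V$ of size at most $d$, its left and right *ends*. The ends may intersect. Their elements are the *legs*, and only legs may be isolated. Write $|\alpha|$ for the number of vertices, and $\alpha^\top$ for the shape with its ends exchanged. All shapes, and all products of shapes below, have at most $T_*=(\log n)^{1/3}$ vertices.

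Each vertex $v$ carries a deterministic *list* $W_v\subseteq[n]$. A *labeling* is an injective map $\phi$ with $\phi(v)\in W_v$. Put
$$\chi_\alpha(\phi)=\prod_{uv\in E(\alpha)}A_{\phi(u)\phi(v)},\qquad \langle\alpha\rangle=p^{|\alpha|}\,\mathbb E\sum_\phi\chi_\alpha(\phi)\,f_{\phi(U)}\cdot f_{\phi(V)}.$$

A shape is *rainbow* if its lists are pairwise disjoint. Assign each element of $[n]$ to a uniformly random vertex of $\alpha$, and delete it from the other lists. This writes any sum over labelings as $|\alpha|^{|\alpha|}$ times an average of rainbow sums. We call this *color-coding*.

Fix the labels of the $k$ legs. The sum $p^{|\alpha|-k}\sum_\phi\chi_\alpha(\phi)$ has second moment at most $|\alpha|!$, because labelings with different images are uncorrelated. Hence
$$|\langle\alpha\rangle|\le4^dn^d\sqrt{|\alpha|!}\le n^{d+1}.\tag{2}$$

A *variant* of $\alpha$ is specified by toggling a set of edges between legs and choosing new ends with the same union. There are at most $C_0=3^{2d}2^{2d^2}$ choices. Summing over the toggles produces a multiple of the indicator that the legs are labeled by a clique. Summing over the ends then produces the left side of (1). The result is zero if there are at least two legs, and otherwise the second moment bound applies. Thus
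$$\Big|\sum_{\alpha'\text{ variant of }\alpha}\langle\alpha'\rangle\Big|\le\sqrt{|\alpha|!}.\tag{3}$$

### Separations

A *separation* is a pair $(X,Y)$ covering the vertices, with $U\subseteq X$, $V\subseteq Y$, and no edge between $X\setminus Y$ and $Y\setminus X$. Its *cut* is $X\cap Y$. Let $s(\alpha)$ be the minimum size of a cut. By Menger's theorem there are $s(\alpha)$ disjoint $U$–$V$ paths. Every minimum cut consists of one vertex from each of them.

The minimum separations form a lattice, with meet $(X\cap X',Y\cup Y')$ and join $(X\cup X',Y\cap Y')$. Let $X_{\min}$ and $X_{\max}$ be the left sides of its least and greatest elements, and put
$$\ell(\alpha)=|X_{\max}\setminus X_{\min}|.$$

A *pendant component* is a component of $\alpha-S$ without legs, for some minimum cut $S$. Its *arity* is the size of its neighborhood. It avoids the Menger paths, and therefore avoids every minimum cut.

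**Lemma 2.** Fix a maximal chain of minimum separations of $\alpha$.

(a) For every pendant component $Z$, some step of the chain keeps the cut and only moves $Z$ from right to left.

(b) Take the part of $\alpha$ between two members of the chain, with their cuts as ends, and delete the pendant components of $\alpha$. The resulting shape has no pendant component.

*Proof.* (a) The component $Z$ switches sides at some step $i$. Take two minimum separations that differ only in the side of $Z$. Join both with member $i-1$ and then meet both with member $i$. They still differ exactly in $Z$, so by maximality they are these two members.

(b) The induced chain is maximal: a separation inserted at some step extends to $\alpha$ by placing each deleted component on the side it occupies at that step. An original step that keeps the cut moves only pendant components, so no induced step keeps the cut. Now apply (a). ∎

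Let $M_\alpha$ be the matrix indexed by labelings of $U$ and $V$, with entries $p^{|\alpha|-s(\alpha)}\sum_\phi\chi_\alpha(\phi)$, summed over their common extensions.

A *half* is a shape $\beta$ with ends $(U,S)$ and $s(\beta)=|S|$. It defines a random vector indexed by labelings $\sigma$ of $S$:
$$v_\beta(\sigma)=p^{|\beta|-|S|/2}\sum_{\phi|_S=\sigma}\chi_\beta(\phi)f_{\phi(U)}.$$
Inner products and norms of such vectors include the expectation over $G$. Matrix norms are operator norms at a fixed $G$.

We write *w.o.p.* for "with probability $1-\exp(-\Omega(\log^2n))$". All our random quantities are bounded by $n^{O(T_*)}$. The exceptional events therefore contribute $n^{-\omega(1)}$ to expectations, and we omit these contributions.

## 3. Two counting lemmas

**Lemma 3 (norms).** Let $t=|\alpha|$.

(a) W.o.p., $\|M_\alpha\|\le(\log n)^{3t}$.

(b) Suppose $\alpha$ is rainbow and has no pendant component. Insert a deterministic weight $h(\phi)$, with $|h|\le1$, in the sum defining $M_\alpha$. W.o.p. the resulting matrix has norm at most $5\cdot2^t$.

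(c) In (b), suppose no minimum cut contains both $v_1$ and $v_2$. Let $1/n\le\delta\le1$. Suppose that $\sum_{\phi(v_j)}|h(\phi)|\le\delta n$ for $j=1,2$ and every choice of the other labels. Then the bound improves to $5\cdot2^t\delta^{1/4}$.

*Proof.* Assume first that $\alpha$ is rainbow. Let $M$ be the matrix, $s=s(\alpha)$ and $\nu=\lceil\log^2n\rceil$. Expand $\mathbb E\operatorname{tr}(MM^\top)^\nu$ over closed walks of labelings $\phi_1,\dots,\phi_{2\nu}$. Only walks using each variable $A_{ij}$ an even number of times contribute. Regard the labels $\phi_1(U)$ as also occurring at times $0$ and $2\nu+1$.

At step $i$, let $X_i$ be the vertices whose labels occur earlier, and $Y_i$ those whose labels occur later. Every edge is repeated, so $(X_i,Y_i)$ separates the incoming end from the outgoing end. Let $S_i$ be its cut. Counting first and last occurrences, the walk has $|U|+\frac12\sum_i(t-|S_i|)$ distinct labels. So each equality pattern of labels contributes at most
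$$n^d\,p^{\sum_i(|S_i|-s)}.$$

At each step the pattern has at most $(2\nu)^t$ continuations. This bounds the $L^{2\nu}$ norm of $\|M\|$ by $n^{d/2\nu}(2\nu)^t$. Color-coding and Markov's inequality give (a).

For (b), consider a step with $|S_i|=s$. As there are no pendant components, $S_i$ determines $(X_i,Y_i)$. We claim that it also determines the continuation. Labels outside $X_i$ are new, and the labels of the incoming end are known.

Suppose $u\in X_i\setminus Y_i$ has a known label and $uw$ is an edge. The label of $u$ never occurs again. So exactly one variable joining it to $W_w$ has been used an odd number of times before this step, and that variable determines $\phi_i(w)$. This procedure reaches all of $X_i\setminus Y_i$ because there are no pendant components. It reaches $S_i$ along the Menger paths. Such a step therefore has at most $2^t$ continuations.

For (c), suppose $k$ steps have $|S_i|=s$. Each is a first or last occurrence of a label of $v_1$ or $v_2$. So one of these vertices receives at least $k/4$ distinct labels. Summing over those labels first gains a factor $\delta^{k/4}$. Altogether,
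$$\mathbb E\operatorname{tr}(MM^\top)^\nu\le n^d\big(2^t\delta^{1/4}+(2\nu)^tp\big)^{2\nu},$$
with $\delta=1$ in case (b). Since $(2\nu)^t=n^{o(1)}$, Markov's inequality finishes the proof. ∎

Next let $P_1,\dots,P_k$ be shapes with $s(P_i)=s$, where $k\ge2$. Suppose the right end of $P_i$ has size $s$ and is identified with the left end of $P_{i+1}$. Let $t$ be the number of vertices after gluing. Define $[P_1,\dots,P_k]$ like the value $\langle\cdot\rangle$ of the glued graph, but require injectivity only on each part. For example,
$$\langle v_\beta,M_\tau v_{\beta'}\rangle=[\beta,\tau,\beta'^\top].$$

Given an equality pattern $\pi$ of the labels, merge equal vertices, intersect their lists, and reduce edge multiplicities modulo 2. A merged vertex *dies* if it is isolated and is not in one of the two outer ends. The survivors form a shape $\alpha_\pi$. If $z$ vertices die, the *cost* of $\pi$ is $t-|\alpha_\pi|-2z$.

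**Lemma 4 (overlaps).**

(a) Every cost is nonnegative. At cost zero, $s(\alpha_\pi)\ge s$.

(b) At cost zero, each $P_i$ with $i\ge2$ has the following minimum separation. Its left side consists of the vertices whose labels occur in earlier parts. Its right side consists of those whose labels survive or occur in later parts. The same holds with the order of the parts reversed.

(c) If all shapes with at most $t$ vertices have $|\langle\alpha\rangle|\le B$, then
$$[P_1,\dots,P_k]=\sum_{\pi\text{ of cost }0}\theta_\pi\langle\alpha_\pi\rangle+O(n^{-1/2+o(1)}B).$$
Here $0\le\theta_\pi\le1$, and $\theta_\pi=1$ if no vertex dies.

*Proof.* Take a separation $(X,Y)$ of $\alpha_\pi$. Regard the labels of $X$ as also occurring at time $0$, and those of $Y$ at time $k+1$. Every edge of $P_i$ survives or occurs in another part. So the vertices occurring earlier and later form a separation of $P_i$. Call its cut $S_i$. Counting first and last occurrences gives
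$$\sum_i(|P_i|-|S_i|)=2(|\alpha_\pi|+z)-|X|-|Y|.$$
Since $\sum_i|P_i|=t+(k-1)s$, this says
$$\operatorname{cost}(\pi)+|X\cap Y|-s=\sum_i(|S_i|-s)\ge0.$$
This proves the second claim of (a). Now take $X$ to be the left end and $Y$ to be everything. Then $S_1$ is the left end, and $\operatorname{cost}(\pi)=\sum_{i\ge2}(|S_i|-s)$. This proves the rest of (a), and (b).

For (c), split each survivor's list into atoms of the Boolean algebra generated by the lists. There are at most $2^{t^2}=n^{o(1)}$ cases. In each case the number of ways to label the dead vertices is a constant $(\theta_\pi+O(t^2/n))n^z$, where $\theta_\pi$ is the product of the densities of their lists. So $\pi$ contributes
$$p^{\operatorname{cost}(\pi)}\big(\theta_\pi\langle\alpha_\pi\rangle+O(n^{-1+o(1)}B)\big).$$
There are at most $t^t=n^{o(1)}$ patterns. ∎

## 4. Folding and a maximum principle

In §6 we will need shapes carrying many copies of one subgraph, so we allow these from the start. They can be ignored for §5.

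Fix a connected graph $Z$ with $r\le d$ outside neighbors, and an integer $q$ with $2q>d$. A *tagged shape* consists of *ordinary* vertices, which include the legs, and zero or more *tags*. A tag consists of $2q$ copies of $Z$, all attached in the same way to an $r$-set of ordinary vertices, its *base*. Distinct tags have distinct bases. The lists of $Z$ are disjoint from those of the ordinary vertices.

A minimum cut never meets a tag. Indeed, it misses some copy of $Z$, so the base is contained in one side. Moving the whole tag to that side would give a smaller cut.

A tag is *central* if it lies in $X_{\max}\setminus X_{\min}$. Every other tag is disjoint from this set. A tag whose base lies in a minimum cut is central.

Let $N^*$ be the union of the central bases. Call the shape *regular* if some minimum cut contains $N^*$. Shapes without tags are regular.

For a regular shape, take the least and the greatest minimum separations whose cuts contain $N^*$. Call these cuts $S_1$ and $S_2$. They express $\alpha$ as a gluing
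$$\alpha=\beta_1\,\tau\,D\,\beta_2^\top.$$
Here:

- $\beta_i$ is a half with right end $S_i$ and no edges inside $S_i$;
- $D$ consists of $S_2$ and the central tags;
- $\tau$ is the remaining part, and has no tags.

By construction:

> **(S)** The only minimum separation of $\beta_i$ whose cut contains $N^*$ is the trivial one, with right side $S_i$.

Put $e=|\tau|-s(\alpha)$, and call $\alpha$ *tight* if $e=0$. The *folds* of $\alpha$ are the tagged shapes
$$\alpha_i=\beta_i\,D\,\beta_i^\top\qquad(i=1,2).$$
Copies of vertices keep their lists. We also write $D$ for the diagonal matrix $M_D$. Its entries depend only on the labels of $N^*$, so it commutes with $M_\tau$.

**Lemma 5.** Assume (S). Up to the error in Lemma 4(c),
$$\langle\alpha\rangle=\langle v_{\beta_1},M_\tau Dv_{\beta_2}\rangle,\qquad\langle\alpha_i\rangle=\langle v_{\beta_i},Dv_{\beta_i}\rangle.$$

*Proof.* Consider a pattern of cost zero for $[\beta_1,\tau,D,\beta_2^\top]$. Suppose a copy of $Z$ in $D$ shares a label with an earlier part. By Lemma 4(b), all its labels occur earlier, die, and do not occur later. Because of the lists, they occur in $\beta_1\setminus S_1$ and not in $\tau$. Their edges in $\beta_1$ must all cancel against this copy. So they form a pendant component of $\beta_1$ at $S_1$, contradicting (S). The same argument applies to later parts.

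Thus the central tags share no labels, and $N^*$ survives. By Lemma 4(b) and (S), no vertex of $\beta_i\setminus S_i$ shares a label. The pattern is therefore trivial. The second identity is the case of trivial $\tau$. ∎

The *closure* of a shape is everything obtainable from it by repeatedly taking variants, and folds of regular shapes.

**Lemma 6 (bounded growth).** There is a constant $C_1$ such that, after any sequence of these operations, each original ordinary vertex has at most $C_1$ copies.

*Proof.* A *region* is a set $R$ of ordinary vertices that are not legs. Its boundary $\partial R$ consists of the ordinary vertices outside $R$ that share an edge or a base with a vertex of $R$. Variants do not change regions or boundaries. For $|\Gamma|\le2d$ put
$$\rho(\Gamma)=4^d|\Gamma|-\#\{\text{nonempty bases contained in }\Gamma\}.$$
This is nonnegative, and a set of smaller size has smaller $\rho$.

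Let $\Phi(\rho)=(d+1)2^\rho-d$. We show by induction that a region with $|\partial R|\le2d$ contains at most $\Phi(\rho(\partial R))$ copies of a given vertex. The lemma follows by taking $R$ to be all ordinary non-legs. Initially the claim holds because $\Phi\ge1$.

Let $R$ be a region in a fold $\beta D\beta^\top$ of $\alpha$ with middle cut $S$. Write $R=R_1\cup R_0\cup R_2$ and $\partial R=\Gamma_1\cup\Gamma_0\cup\Gamma_2$, for the parts left of $S$, in $S$, and right of $S$. In copy $j$ of $\beta$, the set $(S\setminus R_0)\cup\Gamma_j$ is the cut of a separation that has $R_0\cup R_j$ strictly on the side of $S$. Hence
$$|\Gamma_j|\ge|R_0|\qquad(j=1,2).\tag{4}$$
Also, $R_1$ is a region of $\alpha$ with boundary contained in $\Gamma'=\Gamma_1\cup\Gamma_0\cup R_0$, and symmetrically for $R_2$.

If $R=R_1$ or $R=R_2$, the induction hypothesis applies directly. Otherwise we claim that $\rho(\Gamma')<\rho(\partial R)$. This is clear if $|\Gamma_2|>|R_0|$.

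If $|\Gamma_2|=|R_0|$, then $(S\setminus R_0)\cup\Gamma_2$ is the cut of a nontrivial minimum separation. By (S), some central base meets $R_0$. That base is contained in $\Gamma'$ but not in $\partial R$. Conversely, no base contained in $\partial R$ meets $\Gamma_2$. Such a base would lie in this minimum cut, so it would be central and lie in $S$. This proves the claim.

The same holds for $R_2$. So $R$ contains at most $2\Phi(\rho(\partial R)-1)+d=\Phi(\rho(\partial R))$ copies. ∎

We will start only from shapes with at most one tag. Their closures are finite up to isomorphism, and every member has at most $J=C_1^d$ tags.

**Lemma 7.** Start from a shape $\beta D\beta^\top$, where $\beta$ is a half without tags and $D$ has one tag. Throughout its closure, every region that meets a base has $|\partial R|>r$.

*Proof.* Use induction and the notation above. If $R_1$ or $R_2$ meets a base, use the induction hypothesis and (4). If $R_0$ meets a base of $D$, that base lies in $R_0\cup\Gamma_0$, so $|\partial R|\ge|\Gamma_0|+2|R_0|>r$. This also covers the initial shape.

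Otherwise a noncentral base meets $R_0$ and lies in $\Gamma_1\cup\Gamma_0\cup R_0$. Equality in (4) for $j=2$ would put its mirror tag between two minimum separations of $\beta$, making it central in $\alpha$. So $|\partial R|>|\Gamma_1|+|\Gamma_0|+|R_0|\ge r$. ∎

**Lemma 8 (bounded orbits).** There is a constant $C_2$ such that, from any shape with at most $J$ tags, variants and folds of *tight* shapes generate at most $C_2$ isomorphism classes.

*Proof.* We divide the ordinary vertices into a *skeleton* and *pieces*. Initially the skeleton consists of the legs and bases, and the other ordinary vertices form one piece.

For a piece $P$, consider pairs $(X,Y)$ with union $P\cup\partial P$ such that no edge meeting $P$ joins $X\setminus Y$ to $Y\setminus X$. Suppose one of them satisfies
$$|X\cap Y|<\min(|X\cap\partial P|,\ |Y\cap\partial P|).\tag{5}$$
Then add $X\cap Y$ to the skeleton, and replace $P$ by $P\setminus X$ and $P\setminus Y$. Both have smaller boundary than $P$. The process therefore stops with boundedly many pieces and skeleton vertices.

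We claim that folding a tight shape keeps every copy $P$ of a piece intact. Let $(X,Y)$ be a minimum separation whose cut contains $N^*$. By tightness it is unique on the ordinary vertices. Since (5) fails, we may assume that its cut has at least $|Y\cap\partial P|$ vertices in $P\cup\partial P$. Then $(X\cup P\cup\partial P,\ Y\setminus P)$ is a separation whose cut is no larger and still contains $N^*$. Uniqueness gives $P\subseteq X\setminus Y$, as claimed.

Every generated shape thus consists of copies of skeleton vertices, edges among them, tags, and intact copies of pieces. By Lemma 6 there are boundedly many of each. So there are boundedly many ways to assemble them and choose the ends. ∎

We now order the shapes in a closure. Form $\alpha^\circ$ by deleting the edges between legs and coloring each vertex by its list and by whether it is a leg. Enumerate the finite graphs $F_1,F_2,\dots$ with these colors. Order shapes lexicographically by
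$$\operatorname{key}(\alpha)=\big(-\#\text{legs},\ \hom(\alpha^\circ,F_1),\ \hom(\alpha^\circ,F_2),\dots\big),$$
where homomorphisms preserve colors. Variants have equal keys.

**Lemma 9.** A tight shape either has a fold with larger key, or is a *square*. Here "square" means that $\alpha^\circ\cong\alpha_1^\circ$ and $\langle\alpha\rangle=\langle\alpha_1\rangle$.

*Proof.* Let $S=S_1=S_2$, and suppose neither fold has larger key. Together the folds have $2|U\cup V|-|S\cap(U\triangle V)|$ legs. So both have $|U\cup V|$ legs, and $S$ avoids $U\triangle V$. Every edge between legs then lies within one end. Such edges do not affect values, because $f$ is supported on cliques. Delete them.

For a map $\sigma:S\to F$, let $a_i(\sigma)$ and $b(\sigma)$ count its extensions to homomorphisms of $\beta_i$ and $D$. Then
$$2\hom(\alpha^\circ,F)\le2\sum_\sigma a_1a_2b\le\sum_\sigma(a_1^2+a_2^2)b=\hom(\alpha_1^\circ,F)+\hom(\alpha_2^\circ,F).$$
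At the first index where the three counts were not all equal, one fold would have the larger key. So they are always equal, and $a_1b=a_2b$ for all $F$ and $\sigma$.

Two graphs with equal homomorphism counts into every target are isomorphic. Indeed, inclusion–exclusion gives equal counts of homomorphisms that are onto on vertices and edges, so each graph maps onto the other. The same argument works with the images of $S$ prescribed.

Hence $\beta_1D\cong\beta_2D$ by an isomorphism fixing $S$. Removing the pendant components at $S$ gives $\beta_1\cong\beta_2$. Also $\alpha^\circ\cong\alpha_1^\circ$, so a count of edges shows that none remain inside $S$. The values are therefore equal. ∎

**Proposition 10 (maximum principle).** There is a constant $\varepsilon>0$ with the following property. On the closure of a shape with at most one tag, let
$$w(\alpha)=K^{\#\text{ordinary vertices}}\,L^{\#\text{tags}},\qquad x(\alpha)=\langle\alpha\rangle/w(\alpha).$$
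Suppose that $w(\alpha)\ge\sqrt{|\alpha|!}$, and that for some $b\ge1$:

(i) every irregular shape has $|x(\alpha)|\le b$;

(ii) every regular shape has $x(\alpha_1),x(\alpha_2)\ge-b$ and
$$|x(\alpha)|\le b+\varepsilon^{e}\sqrt{(x(\alpha_1)+b)(x(\alpha_2)+b)}.$$

Then $|x(\alpha)|\le b/\varepsilon$ throughout the closure.

*Proof.* Suppose not. Divide $x$ and $b$ by $\max|x|$, so that $\max|x|=1$ and $b\le\varepsilon$. Take the orbit of a maximizer, as in Lemma 8. Let $y_j$ be the maximum of $|x|$ over the shapes in this orbit that have one of its $j$ largest keys. Put $y_0=0$.

By (i), (ii) and Lemma 9, a nonsquare with the $j$th key has $|x|\le3\sqrt{y_{j-1}+\varepsilon}$. Every square has $x\ge-\varepsilon$. By (3), the sum of $x$ over the variants of a shape is at most $\varepsilon$. This bounds the squares from above too, and gives
$$y_j\le3C_0\sqrt{y_{j-1}+\varepsilon}.$$
There are at most $C_2$ keys. For a sufficiently small constant $\varepsilon$, all $y_j$ are therefore below 1, a contradiction. ∎

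In checking (ii) we will use $w(\alpha)=K^e\sqrt{w(\alpha_1)w(\alpha_2)}$. When $e=0$, the matrix $M_\tau$ is diagonal and $\|M_\tau\|\le1$.

## 5. A polylogarithmic bound

Let $H(\Lambda,T)$ be the statement that $|\langle\alpha\rangle|\le\Lambda^{|\alpha|}$ for all shapes with $|\alpha|\le T$ and all lists. The empty shape always satisfies this bound.

**Proposition 11.** $H((\log n)^{3d+5},T_*/C)$ holds for a constant $C$.

*Proof.* Suppose all shapes with at most $T$ vertices have $|\langle\alpha\rangle|\le n^a$. Take an untagged shape with at most $T/C_1$ vertices. Every member of its closure has at most $T$ vertices.

Put $K=(\log n)^{3d+4}$ and $b=1+n^{a-1/3}$. For $e\ge1$, Lemma 3(a) gives, w.o.p.,
$$\|M_\tau\|\le(\log n)^{3(d+1)e}\le(\varepsilon K)^e.$$
Lemma 5 and Cauchy–Schwarz now verify (ii). Proposition 10 gives
$$|\langle\alpha\rangle|\le\varepsilon^{-1}K^{|\alpha|}(1+n^{a-1/3})\qquad(|\alpha|\le T/C_1).$$

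Since $K^{|\alpha|}=n^{o(1)}$, we may replace $a$ by $\max(a-1/4,1/4)$ on the smaller range. Start from (2). After boundedly many rounds $a=1/4$, and one more round proves the claim. ∎

## 6. Removing the logarithms

Throughout this section assume $H(\Lambda,T)$, with $T\le T_*$ and $\Lambda\le(\log n)^{6d+10}$. Then $\Lambda^{O(T)}=n^{o(1)}$. The errors in Lemmas 4 and 5 are $n^{-1/2+o(1)}$. They are negligible against every bound below, and we omit them. A product with $t\le T$ vertices satisfies
$$|[P_1,\dots,P_k]|\le T^{O(t)}\Lambda^t.\tag{6}$$

A statement holds *for small $t$* if there is a constant $C\ge2$ such that it holds whenever $\Lambda\ge T^C$ and $1\le t\le T/C$. By enlarging $C$ we may:

- use earlier statements at size $O(t)$;
- assume that $\Lambda$ exceeds any given constant;
- bound $T^{O(t)}$ by $\Lambda^{\eta t}$, for any given constant $\eta>0$.

For a connected graph $Z$ attached to a set $N$, let $g_Z=p^{|Z|}\sum_\phi\chi(\phi)$. The sum is over labels of $Z$, and $\chi$ includes the edges meeting $Z$. This is a function of the labels of $N$, and we also view it as a diagonal matrix.

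**Definition.** $\mathrm{Tail}(r,a)$ means that the following holds for small $t$. Let $\beta$ be a half, and attach a pendant component $Z$ of arity $r$ at its right end. If the result is a rainbow shape with at most $t$ vertices, then
$$\big\|g_Z\,\mathbf 1\{|g_Z|>\Lambda^{a|Z|}\}\,v_\beta\big\|\le\Lambda^{-5t}.$$

This property is preserved when $a$ increases. For every $q\ge1$, its left side is at most
$$\Lambda^{-a(q-1)|Z|}\,\|g_Z^qv_\beta\|.\tag{7}$$
By (6), $\|g_Z^qv_\beta\|\le T^{O(t+q|Z|)}\Lambda^{t+q|Z|}$. Take the least $q$ with $q|Z|\ge9t/(a-1)$. This shows that
$$\mathrm{Tail}(r,a)\text{ holds for every }r\text{ and every fixed }a\in(1,2].\tag{8}$$
Our goal is to obtain some $a<1$.

### Truncating pendant components

A *bundle* is a set of pendant components with the same neighborhood. Its size is their total number of vertices.

**Lemma 12.** The following holds for small $t$. Let $|\alpha|\le t$. Give each pendant component $Z$ an exponent $a_Z$, from a fixed finite subset of $(0,2]$, such that $\mathrm{Tail}(\operatorname{arity}Z,a_Z)$ holds. Then
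$$|\langle\alpha\rangle|\le T^{O(t)}\Lambda^{|\alpha|-\ell(\alpha)+\sum_Za_Z|Z|}.$$
Suppose also that there are two bundles of size at least $m$, with $a_Z\ge1$ on both. If they are adjacent respectively to two distinct vertices of one Menger path, the bound improves by a factor $\Lambda^{-m/4}$.

*Proof.* By color-coding, assume $\alpha$ is rainbow. Cut it along a maximal chain of minimum separations. Assign each edge to the first part containing both its endpoints. This gives the exact factorization
$$\langle\alpha\rangle=\langle v_{\rm L},M_1\cdots M_kv_{\rm R}\rangle.$$
By (6), $\|v_{\rm L}\|\,\|v_{\rm R}\|\le T^{O(t)}\Lambda^{|\alpha|-\ell(\alpha)}$. By Lemma 2(a), each $g_Z$ is one of the factors $M_i$. From right to left, replace each $g_Z$ by $g_Z\mathbf 1\{|g_Z|\le\Lambda^{a_Z|Z|}\}$.

Condition on the variables that determine the $g_Z$. They are independent of the variables on the other edges, so the truncated factors act as deterministic weights. By Lemmas 2(b) and 3(b), every truncated product $M_i\cdots M_k$ has norm at most $5\cdot2^t\Lambda^{\sum a_Z|Z|}$ w.o.p.

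In each replacement, the factors to the left form the vector of a half. The replacement therefore changes the value by at most
$$\Lambda^{-5t}\cdot5\cdot2^t\Lambda^{2t}\cdot T^{O(t)}\Lambda^t=T^{O(t)}\Lambda^{-2t}.$$
These errors fit within both claimed bounds. The first bound follows.

For the second, let a bundle have neighborhood $N$, let $v\in N$, and let $g$ be the product of its $g_Z$. Consider the shape formed by $N$ and the bundle, with ends $N\setminus\{v\}$ and $N$. It has no pendant component, and its matrix has entries $pg$. So by Lemma 3(b) and Cauchy–Schwarz, w.o.p.
$$\sum_{\phi(v)}|g|\le5\cdot2^tn\quad\text{for all choices of the other labels.}$$
The product of all truncated weights, divided by $\Lambda^{\sum a_Z|Z|}$, is at most $\Lambda^{-m}|g|$ in absolute value. Two vertices of one Menger path lie in no common minimum cut. Hence Lemma 3(c) applies with $\delta=\min(1,5\cdot2^t\Lambda^{-m})$. ∎

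### Tags are almost positive

Suppose $Z$ and its neighbors have pairwise disjoint lists. Write $g=g_Z$, and let $g^{[j]}$ be the corresponding normalized sum over $j$ disjointly labeled copies of $Z$. Thus a tag acts as $g^{[2q]}$.

**Lemma 13.** W.o.p., for all labels of the base,
$$g^{[2q]}\ge(g/2)^{2q}-(8q)^{2q}.$$

*Proof.* Expand $g\,g^{[j]}$ according to the overlap between the new copy and the old ones. As in Lemma 4, each shared label that survives contributes a factor $p$. The remaining normalized sum is $n^{o(1)}$ by Lemma 3(a).

If the overlap is nonempty and all shared labels die, connectivity forces the new copy to coincide with one old copy. So, with $\sigma^2=\prod_{v\in Z}(|W_v|/n)\le1$,
$$g\,g^{[j]}=g^{[j+1]}+j\sigma^2g^{[j-1]}+O(n^{-1/2+o(1)}).$$
Iterating amplifies the error by at most $(\log n)^{O(T_*)}$. Thus $g^{[2q]}=P(g)+o(1)$, where $P$ is the monic Hermite polynomial given by this recurrence.

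The roots of $P$ are the eigenvalues of a symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $\sigma\sqrt j$, for $j<2q$. So they lie in $[-2q,2q]$. If $|g|\ge4q$, then $P(g)\ge(g/2)^{2q}$. Otherwise $|P(g)|\le(6q)^{2q}$ and $(g/2)^{2q}\le(2q)^{2q}$. ∎

### Improving the tails

**Proposition 14.** There is a constant $a<1$ such that $\mathrm{Tail}(r,a)$ holds for all $0\le r\le d$.

*Proof.* Use downward induction on $r$. Suppose $\mathrm{Tail}(r',1-\zeta)$ holds for $r<r'\le d$, where $0<\zeta\le1/4$. For $r=d$ this is vacuous. Put
$$\eta=\frac{\zeta}{4(J+1)},\qquad\gamma=\frac{\zeta}{5J}.$$

Let $\beta,Z,t$ be as in the definition of $\mathrm{Tail}$, and let $N$ be the neighborhood of $Z$. Choose the least $q$ such that the size $m=2q|Z|$ of a tag satisfies
$$m\ge t\cdot\max(d+1,\ 2C_1,\ 80/\gamma).$$
Then $m=O(t)$ and $2q>d$.

Cut $\beta$ at its least minimum separation whose cut contains $N$. This gives $\beta=\beta_0\tau_0$, where $\beta_0$ satisfies (S) for $N^*=N$. Let $\alpha_0=\beta_0D\beta_0^\top$, where $D$ has one tag, based at $N$.

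Every shape in the closure of $\alpha_0$ has at most $m$ ordinary vertices, and at most $(J+1)m$ vertices in all. We apply Proposition 10 to this closure with
$$K=\Lambda^3,\qquad L=\Lambda^{(1-\gamma)m},\qquad b=2.$$
These weights satisfy
$$w(\alpha)\ge\Lambda^{|\alpha|-\zeta m/5}.\tag{9}$$

**Step 1: irregular shapes.** We show that $|\langle\alpha\rangle|\le T^{O(m)}\Lambda^{|\alpha|-\zeta m/4}$. By (9), this gives (i). Unless stated otherwise, use $a_Z=1+\eta$ in Lemma 12, as (8) allows. Note that $\eta|\alpha|\le\zeta m/4$.

*Case A: the base of some central tag lies in no minimum cut.* If no pendant component meets this tag, the pendant components have total size at most $\ell(\alpha)-m$. Lemma 12 then gives the bound.

Otherwise a pendant component $Z'$ meets the tag. It cannot be just one copy of $Z$, since the base lies in no minimum cut. So it contains a base vertex, and hence the whole tag. By Lemma 7, applied to its ordinary vertices, it has arity greater than $r$. We may therefore take $a_{Z'}=1-\zeta$, and Lemma 12 again gives the bound.

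*Case B: every central base lies in some minimum cut.* By color-coding, assume $\alpha$ is rainbow. Choose a maximal family $\mathcal N$ of central tags whose bases lie in a common minimum cut. Let $N_0$ be the union of these bases. Let $(X^-,Y^-)$ and $(X^+,Y^+)$ be the least and greatest minimum separations whose cuts contain $N_0$.

By irregularity there is another central tag, with base $N'$. We claim that $N'\not\subseteq X^+\cap Y^-$. Otherwise, take a minimum separation whose cut contains $N'$, join it with $(X^-,Y^-)$, and meet the result with $(X^+,Y^+)$. The new cut contains $N_0\cup N'$, contradicting maximality.

By symmetry, assume some $v\in N'$ lies in $X^-\setminus Y^-$. Let $\psi$ be the half consisting of $X^-$ and the tags of $\mathcal N$, without the edges inside $S=X^-\cap Y^-$. It contains the tag based at $N'$. Taking a meet with $(X^-,Y^-)$ shows that this tag is a bundle in $\psi$.

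Expand $\|v_\psi\|^2=[\psi,\psi^\top]$, which has $t'=2|\psi|-|S|$ vertices. For a pattern of cost zero, consider the minimum separation of the second copy given by Lemma 4(b).

- If its cut misses a vertex of $N_0$, a whole tag dies. Then $|\langle\alpha_\pi\rangle|\le\Lambda^{t'-m}$.
- Otherwise, by minimality of $X^-$, the only shared labels outside $S$ belong to whole copies of $Z$ in tags of $\mathcal N$. So $\alpha_\pi$ is $\psi\psi^\top$ with some of those copies deleted. The tag based at $N'$ and its mirror image are bundles in it. They are adjacent to $v$ and its mirror image, which are distinct vertices of one doubled Menger path. Lemma 12 gives $|\langle\alpha_\pi\rangle|\le T^{O(m)}\Lambda^{(1+\eta)t'-m/4}$.

Now apply Cauchy–Schwarz to $\langle\alpha\rangle$ at $S$, using (6) for the other half. We get
$$|\langle\alpha\rangle|\le T^{O(m)}\Lambda^{(1+\eta)|\alpha|-m/8},$$
which suffices because $\zeta\le1/4$.

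**Step 2: regular shapes.** Write $v_i=v_{\beta_i}$ and $u_i=|D|^{1/2}v_i$. The matrix $D$ has one factor $g^{[2q]}$ for each central tag. By Lemma 13, w.o.p.
$$0\le|D|-D\le T^{O(m)}\sum_{D'}|D'|,$$
where $D'$ ranges over the products with one factor omitted. By (6),
$$\langle v_i,|D'|v_i\rangle\le\|v_i\|\,\|D'v_i\|\le T^{O(m)}\Lambda^{|\alpha_i|-m}.$$
Lemma 5 and (9) now give
$$\|u_i\|^2\le\langle\alpha_i\rangle+w(\alpha_i),\qquad|\langle\alpha\rangle|\le\|u_1\|\,\|M_\tau u_2\|.\tag{10}$$
This proves $x(\alpha_i)\ge-1$, and proves (ii) when $e=0$.

For $e\ge1$ put $Q=M_\tau^\top M_\tau$. For all $\theta>0$ and $j\ge1$,
$$\|M_\tau u\|^2\le\theta\big(\|u\|^2+\theta^{-j}\langle u,Q^ju\rangle\big).\tag{11}$$
Take $\theta=\Lambda^{4e}$ and $j=\lceil m/e\rceil$. By (6) and (9),
$$\theta^{-j}\langle u_2,Q^ju_2\rangle\le\theta^{-j}\|Dv_2\|\,\|Q^jv_2\|\le T^{O(m)}\Lambda^{|\alpha_2|-2je}\le w(\alpha_2).$$
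Since $\sqrt\theta/K^e=\Lambda^{-e}\le\varepsilon^e$, inequalities (10) and (11) prove (ii).

**Step 3: the tail bound.** Proposition 10 gives $|\langle\alpha_0\rangle|=O(\Lambda^{6t+(1-\gamma)m})$. By Lemmas 5 and 13, and (6),
$$\|g^qv_{\beta_0}\|^2\le T^{O(m)}\Lambda^{6t+(1-\gamma)m}.$$

As $\beta$ is rainbow, $v_\beta=M_{\tau_0}^\top v_{\beta_0}$. Also $g$ commutes with $M_{\tau_0}$, since $N$ lies in both its ends. Using (6) for the second factor below,
$$\|g^qv_\beta\|^2\le\|g^qv_{\beta_0}\|\,\|g^qM_{\tau_0}M_{\tau_0}^\top v_{\beta_0}\|\le T^{O(m)}\Lambda^{6t+(1-\gamma/2)m}.$$
For $a=1-\gamma/4$, expression (7) is therefore at most $T^{O(m)}\Lambda^{4t-\gamma m/8}\le\Lambda^{-5t}$. This proves $\mathrm{Tail}(r,1-\gamma/4)$ and completes the induction. ∎

### Improving all shapes

**Proposition 15.** There are constants $C\ge2$ and $0<\gamma_0\le1/2$ such that, under the assumptions of this section, $T\ge C$ and $\Lambda\ge T^C$ imply $H(\Lambda^{1-\gamma_0},T/C)$.

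*Proof.* Write the exponent in Proposition 14 as $a=1-4\gamma$. Let $t$ be small, and take an untagged shape with at most $t/C_1$ vertices. We apply Proposition 10 to its closure, with $K=\Lambda^{1-\gamma}$ and $b=2$. By Lemma 5, only the upper bound in (ii) for $e\ge1$ needs checking.

Put $j=\lceil t/(\gamma e)\rceil$, and expand $\langle v_{\beta_2},Q^jv_{\beta_2}\rangle$ by Lemma 4. Consider a pattern of cost zero. By (S), the two outer copies of $\beta_2$ share no labels outside their cuts. By Lemma 4(a), these cuts remain minimum. Hence
$$|\alpha_\pi|\le t+2je,\qquad|\alpha_\pi|-\ell(\alpha_\pi)\le|\alpha_2|\le t.$$
Lemma 12, with every $a_Z=a$, gives
$$|\langle\alpha_\pi\rangle|\le T^{O(t)}\Lambda^{|\alpha_\pi|-(1-a)\ell(\alpha_\pi)}\le T^{O(t)}\Lambda^{t+2aje}.$$

Take $\theta=\Lambda^{2(1-2\gamma)e}$. Then
$$\theta^{-j}\langle v_{\beta_2},Q^jv_{\beta_2}\rangle\le T^{O(t)}\Lambda^{t-4\gamma je}\le1.$$
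Since $\sqrt\theta/K^e=\Lambda^{-\gamma e}\le\varepsilon^e$, inequality (11) proves (ii).

Thus $|\langle\alpha\rangle|\le(2/\varepsilon)\Lambda^{(1-\gamma)|\alpha|}$. For nonempty $\alpha$ this is at most $\Lambda^{(1-\gamma/2)|\alpha|}$. Take $\gamma_0=\gamma/2$. ∎

## 7. Proof of Theorem 1

**Iteration.** With the constants of Proposition 15, put
$$T_i=2C^i,\qquad\Lambda_i=\Lambda_0^{(1-\gamma_0)^{-i}}.$$
Choose the constant $\Lambda_0$ so large that $\Lambda_i\ge T_i^C$ for all $i\ge0$. This is possible because $\log\Lambda_i$ grows exponentially in $i$, while $\log T_i$ grows linearly.

Let $i$ be the first index with $\Lambda_i\ge(\log n)^{3d+5}$. Then $\Lambda_i\le(\log n)^{6d+10}$ and $T_i=(\log\log n)^{O(1)}$. Proposition 11 gives $H(\Lambda_i,T_i)$. Applying Proposition 15 a total of $i$ times gives $H(\Lambda_0,2)$.

**Constant probability.** Apply $H(\Lambda_0,2)$ to the edgeless shapes with ends $(\{u\},\{v\})$ and $(\{u\},\{u\})$, with all lists equal to $[n]$. We get
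$$\mathbb E\Big|p\sum_if_{\{i\}}\Big|^2\le\Lambda_0^2+p\Lambda_0\le2\Lambda_0^2.$$

On $\mathcal E$, equation (1) gives $|f_\emptyset|^2=c$ and $|f_{\{i\}}|^2+2f_\emptyset\cdot f_{\{i\}}=-p$. Therefore
$$2f_\emptyset\cdot p\sum_if_{\{i\}}\le-p^2n=-1,\qquad\text{so}\qquad\Big|p\sum_if_{\{i\}}\Big|^2\ge\frac1{4c}.$$
Hence $\Pr[\mathcal E]\le8c\Lambda_0^2$. Taking $c=1/(16\Lambda_0^2)$ gives $\mathbb E\,\vartheta_d(G)\ge c\sqrt n/2$.

**High probability.** We use the self-bounding inequality of [BLM]. Let $F\ge0$ be a function of independent variables, and let $F_i$ not depend on the $i$th variable. If $0\le F-F_i\le1$ and $\sum_i(F-F_i)\le F$, then for $0<u\le\mathbb EF$,
$$\Pr[F\le\mathbb EF-u]\le\exp\big(-u^2/(2\,\mathbb EF)\big).$$

Let the $i$th variable record the edges from $i$ to earlier vertices. Put $F=\vartheta_d(G)$ and $F_i=\vartheta_d(G-i)$. A feasible functional for $G-i$ extends to $G$ by setting $x_i=0$. An optimal functional $\tilde{\mathbb E}$ for $G$ restricts to $G-i$. So
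$$0\le F-F_i\le\tilde{\mathbb E}x_i\le1,\qquad\sum_i(F-F_i)\le F.$$
Taking $u=\mathbb EF/2$ gives
$$\Pr[\vartheta_d(G)\le c\sqrt n/4]\le\exp(-c\sqrt n/16).$$
The theorem follows with $c_d=c/16$. ∎

## References

- [AMP] K. Ahn, D. Medarametla, A. Potechin. Graph matrices: norm bounds and applications. arXiv:1604.03423.
- [AYZ] N. Alon, R. Yuster, U. Zwick. Color-coding. *J. ACM* 42 (1995).
- [BHK+] B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. *SIAM J. Comput.* 48 (2019).
- [BLM] S. Boucheron, G. Lugosi, P. Massart. A sharp concentration inequality with applications. *Random Structures & Algorithms* 16 (2000).
- [Chu] J. Chuzhoy. On vertex sparsifiers with Steiner nodes. STOC 2012.
- [FK] U. Feige, R. Krauthgamer. The probable value of the Lovász–Schrijver relaxations for maximum independent set. *SIAM J. Comput.* 32 (2003).
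- [HKP] S. Hopkins, P. Kothari, A. Potechin. SoS and planted clique: tight analysis of MPW moments at all degrees and an optimal lower bound at degree four. arXiv:1507.05230.
- [Juh] F. Juhász. The asymptotic behaviour of Lovász' ϑ function for random graphs. *Combinatorica* 2 (1982).
- [KM] D. Kunisky, S. Mao. Improved polynomial-time algorithms for detecting and recovering planted Θ(√n)-cliques. arXiv:2609.24780.
- [KPX] P. Kothari, A. Potechin, J. Xu. Sum-of-squares lower bounds for independent set in ultra-sparse random graphs. arXiv:2406.18429.
- [Lov] L. Lovász. Operations with structures. *Acta Math. Acad. Sci. Hungar.* 18 (1967).
- [MPW] R. Meka, A. Potechin, A. Wigderson. Sum-of-squares lower bounds for planted clique. STOC 2015.
- [Pang] S. Pang. SOS lower bound for exact planted clique. CCC 2021.
- [PX] A. Potechin, J. Xu. Sharp Lovász-theta bounds on random graphs. arXiv:2609.30064.
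- [RS] P. Raghavendra, T. Schramm. Tight lower bounds for planted clique in the degree-4 SOS program. arXiv:1507.05136.
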